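# The defect of a general hypersurface tends to zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Griffiths conjectured that a Zariski-dense entire curve in $\mathbb P^n$ has defect at most $(n+1)/d$ with respect to a smooth hypersurface of degree $d$. For a Zariski-general hypersurface we prove this up to logarithmic factors, for every entire curve. In particular the defect tends to zero as $d\to\infty$, in every dimension. For $d\le \exp(n)$ we prove the conjectured bound up to an absolute constant. It follows that a Zariski-general hypersurface of degree $d\ge 3200\,n\log(28n)$ and its complement are Kobayashi hyperbolic. The best previous bound on a Zariski-open set had order $n^4$.

## 1. Introduction

Throughout, $n\ge2$, an *entire curve* is a nonconstant holomorphic map $f:\mathbb C\to\mathbb P^n$, and *general* means "in a nonempty Zariski-open set". We write $T_f$, $m_f$, $N_f$ and $N_f^{[k]}$ for the characteristic, proximity, counting and $k$-truncated counting functions [NW]. The sign $\|$ means "outside a set of radii of finite measure". The defect of a hypersurface $D$ of degree $d$ is
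$$\delta_f(D)=1-\limsup_{r\to\infty}\frac{N_f(r,D)}{d\,T_f(r)}.$$

### 1.1. Previous results

Griffiths' conjecture [Gri] predicts that $\delta_f(D)\le (n+1)/d$ when $D$ is smooth and $f$ is Zariski dense. The defect relations of Eremenko–Sodin [ES] and Ru [Ru] need many hypersurfaces and say nothing about a single one.

For one general hypersurface of very large degree, Huynh–Vu–Xie [HVX] proved $T_f\le N^{[1]}_f(r,D)+o(T_f)\ \|$ for Zariski-dense curves. Brotbek–Deng [BD] proved it for all entire curves. Such arguments recover only a small fraction of the expected coefficient $d$. For example, the coefficient in [HHMX] for $n=2$ is asymptotic to about $0.093\,d$.

Small defects are known for special hypersurfaces of Fermat–Waring type; see [Hu]. A sharp second main theorem in dimension two appears in the recent preprint [Surf]. For $n\ge3$ it was, to my knowledge, open whether the defect of a general hypersurface tends to zero with the degree.

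Hyperbolicity of general hypersurfaces of large degree is due to Siu [Siu] and Brotbek [Bro]. The best known bound in arbitrary dimension is $d\ge16(2n-3)^3(10n-11)$, due to Bérczi–Kirwan [BK]; see also [Cad]. Their bound for algebraic degeneracy of entire curves also has order $n^4$.

Guo–Hou–Xie [GHX] recently obtained, for large $n$, the sharp thresholds $2n-2$ for hypersurfaces and $2n+1$ for complements, for *almost every* equation. They note that this does not give the statement even for very general equations, and they ask for a Zariski-open version.

### 1.2. New results

**Theorem 1.** *Let $s\ge1$ be an integer, and put*
$$\nu=n(1+\log(sn)),\qquad \kappa=108(s+3)\,\nu\,(d/\nu)^{n/(sn+1)}.$$
*If $d>\kappa$, then a general hypersurface $D\subset\mathbb P^n$ of degree $d$ contains no entire curve, and every entire curve $f$ satisfies*
$$(d-\kappa)\,T_f(r)\le N_f^{[sn]}(r,D)+o(T_f(r))\quad\|.$$

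**Corollary 2.** *Let $D\subset \mathbb P^n$ be general of degree $d\ge3$.*

*(a) There is an absolute constant $C$ such that every entire curve not contained in $D$ satisfies*
$$\delta_f(D)\le C\,\frac{n\log d\,\log(n\log d)}{d}.$$

*(b) If $d\ge3200\,n\log(28n)$, then $D$ is Kobayashi hyperbolic, and $\mathbb P^n\setminus D$ is hyperbolic and hyperbolically embedded.*

*(c) Every entire curve not contained in $D$ satisfies*
$$(d-864\,d^{\,n/(n+1)})\,T_f(r)\le N_f^{[n]}(r,D)+o(T_f(r))\quad\|.$$

For nondegenerate curves the logarithms can be removed in a wide range of degrees.

**Theorem 3.** *Put $k=\lceil2n\log d\rceil^2$. Let $e\ge1$ satisfy $\binom{n+e}{n}>k$, and put $\kappa=11(n+1)(4e+1)$. Suppose that $d>\kappa$ and that $D$ is general of degree $d$. If an entire curve $f$ lies on no hypersurface of degree $e$, then $f(\mathbb C)\not\subset D$ and*
$$(d-\kappa)\,T_f(r)\le N^{[k]}_f(r,D)+o(T_f(r))\quad\|.$$

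**Corollary 4.** *Let $D$ be general of degree $d$.*

*(a) If $d\le\exp(n)$, then $\delta_f(D)\le495\,(n+1)/d$ for every Zariski-dense entire curve.*

*(b) If $n\ge13$ and $d>495(n+1)$, then every entire curve in $D$ or in $\mathbb P^n\setminus D$ lies on a hypersurface of degree $11$.*

Corollary 2(a) settles the asymptotic form of Griffiths' conjecture for general hypersurfaces. It is optimal up to the logarithms, because there are lines meeting $D$ with contact order at least $n$. Corollary 2(b) improves [BK] for all $n\ge5$, and is optimal up to a factor $O(\log n)$.

I do not prove the exact constant $n+1$, nor the Zariski-open statement at the sharp degrees of [GHX].

### 1.3. Method and credit

The method has two points of contact with Brotbek–Deng [BD], whose Wronskians are a model for our auxiliary polynomials. For $D=\{F=0\}$ they define the higher logarithmic connections $\nabla_D^jG=F\,d^j(G/F)$. The identities $\nabla^j_DF=0$ have two consequences.

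First, $W(F,G_1,\dots,G_k)/F$ is a logarithmic jet differential with only a *simple* pole along $D$, although its weight is large. We construct Wronskian-like polynomials $P$ in the $p$-th power of the ideal $(F,F',\dots,F^{(k)})$, of degree far below $pd$. The quotients $P/F^p$ generalize the logarithmic Wronskians, and their small pole order produces the leading coefficient $d$ (§2).

Second, a jet imposes *linear* conditions on the coefficients of $F$. Brotbek and Deng use these conditions to map to a Grassmannian. We bound the slopes of the bundles that the conditions define, and so control the zeros of $P$ without specializing to Fermat-type equations (§3).

Varying the equation follows Clemens, Ein, Voisin [Voi] and Siu [Siu]. Jet differentials vanishing along the jets of a divisor also appear in [CRY]. The count in §2 is modelled on Diophantine approximation [FW] and on Demailly's harmonic-sum estimate [Dem]. The use of linear sections is in the spirit of Riedl–Yang [RY].

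## 2. Auxiliary polynomials

Fix integers $m\ge2$, $d\ge2$, $k\ge1$ and $c\ge0$. Put $\ell=k+1$ and $H_k=\sum_{j=1}^k1/j$. Let $S_j$ be the space of forms of degree $j$ in $m+1$ variables.

A *jet* is $x(t)=\xi_0+\xi_1t+\dots+\xi_kt^k$ with $\xi_j\in\mathbb C^{m+1}$. The coordinates of $\xi_j$ have *weight* $j$. For $F\in S_d$ write
$$F(x(t))\equiv\sum_{j=0}^k\Phi_j(F,x)\,t^j\pmod{t^{k+1}}.$$
Then $\Phi_j$ is linear in $F$, has degree $d$ in $x$, and has weight $j$. For $j\ge1$ it equals $dF(\xi_0)\xi_j$ plus terms in $\xi_0,\dots,\xi_{j-1}$.

For $\mathbf F=(F_0,\dots,F_c)\in S_d^{c+1}$ and $a\in\mathbb C^c$, put $F_a=F_0+\sum a_iF_i$. Let $\mathcal X$ be the variety of triples $(\mathbf F,a,x)$ with $dF_a(\xi_0)\ne0$. Let $\mathcal I\subset\mathcal X$ be defined by $\Phi_j(F_a,x)=0$ for $0\le j\le k$.

The $\Phi_j$ have independent differentials on $\mathcal X$. The variety $\mathcal I$ is an iterated affine bundle over an open subset of the irreducible variety $\{F_a(\xi_0)=0,\ \xi_0\ne0\}$. Hence $\mathcal I$ is smooth and irreducible.

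**Definition.** An *auxiliary polynomial of type $(A,b,p)$* is a nonzero polynomial $P(\mathbf F,a,x)$ with the following properties.

1. Its degree in $a$ is at most $A$.
2. It is homogeneous of some weight $W$, and $P(\mathbf F,a,\lambda x)=\lambda(0)^bP(\mathbf F,a,x)$ for every unit $\lambda$ of $\mathbb C[t]/(t^{k+1})$.
3. It lies in $(\Phi_0,\dots,\Phi_k)^p$ in every local ring of $\mathcal X$.

**Proposition 5.** *Let $\alpha,\beta,w,\tau>0$ and $0<z\le1$. Put $u=c/\alpha+zdm/\beta$. Suppose that*
$$\exp(\tau)\,z^{-m}\prod_{j=0}^k\frac{u+jw}{\tau+jw}<\frac12. \tag{1}$$
*Then there is an auxiliary polynomial with*
$$A/p\le\alpha,\qquad b/p\le\beta+2(m+1)H_k/w.$$

*Proof.* Decreasing $\alpha$ and $\beta$ slightly, we may assume that they are rational. Work over the function field $\Bbbk$ of $S_d^{c+1}$, with $\mathbf F$ the generic point. Set the $0$-th coordinate of $\xi_0$ equal to $1$. The remaining variables are coordinates on $\mathbb A^c\times\mathbb A^m\times\mathbb A^N$, where $N=(m+1)k$.

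In this space let $I_j$ be given by $dF_a(\xi_0)\neq0$ and $\Phi_0=\dots=\Phi_{j-1}=0$. It is integral of codimension $j$. Put $I=I_\ell$ and $n_I=\dim I=c+m+N-\ell$.

Let $p$ tend to infinity through the factorials, and put $y=\exp(-w/p)$. For a vector space graded by weight, write $|V|=\sum_Wy^W\dim V_W$. Let $V$ be the space of polynomials of degree at most $\alpha p$ in $a$ and at most $\beta p$ in $\xi_0$. Let $\overline V$ be its restriction to $I$, which is again graded.

*Step 1. We show that*
$$\limsup\ p^\ell\,|\overline V|/|V|\le z^{-m}\prod_{j=0}^k(u+jw).\tag2$$

Compactify the affine space as
$$\mathbb P^c\times\mathbb P^m\times\mathbb P(1,1^{m+1},2^{m+1},\dots,k^{m+1}),$$
where exponents denote repeated weights. The three tautological $\mathbb Q$-Cartier classes $h_1,h_2,h_3$ are nef, and $h_1^ch_2^mh_3^N=v:=(k!)^{-(m+1)}$.

The closure $\overline I_{j+1}$ is a component of the proper intersection of $\overline I_j$ with a divisor of class $h_1+dh_2+jh_3$. Put $L=\alpha h_1+\beta h_2+\sigma h_3$, with $\sigma>0$. Nefness and induction on $j$ give
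$$\frac{L^{n_I}\cdot\overline I}{n_I!}\le\varphi(\sigma):=\frac{L^{n_I}}{n_I!}\prod_{j=0}^k(h_1+dh_2+jh_3).$$

For rational $\sigma$ and large $p$, the elements of $V$ of weight at most $\sigma p$ are sections of $pL$. Asymptotic Riemann–Roch gives
$$\limsup p^{-n_I}\dim\overline V_{\le\sigma p}\le\varphi(\sigma).$$
By monotonicity this holds for all real $\sigma>0$. Also $\dim\overline V_{\le W}=O((p+W)^{n_I})$, and
$$|\overline V|=w\int_0^\infty\exp(-w\sigma)\dim\overline V_{\le\sigma p}\,d\sigma.$$
By the reverse Fatou lemma,
$$\limsup p^{-n_I}|\overline V|\le w\int_0^\infty\exp(-w\sigma)\varphi(\sigma)\,d\sigma.$$

A monomial $h_1^{i_1}h_2^{i_2}h_3^{i_3}$ of the product contributes to the right side the amount
$$v\,\frac{\alpha^{c-i_1}}{(c-i_1)!}\,\frac{\beta^{m-i_2}}{(m-i_2)!}\,w^{i_3-N},$$
or zero if $i_1>c$, $i_2>m$ or $i_3>N$. On the other hand,
$$|V|\sim p^{n_I+\ell}\,v\,\frac{\alpha^c}{c!}\frac{\beta^m}{m!}w^{-N}.$$
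The ratio of these two coefficients is at most $z^{-m}(c/\alpha)^{i_1}(zm/\beta)^{i_2}w^{i_3}$, since only $i_2\le m$ occurs. Summing over the monomials proves (2).

*Step 2. Imposing multiplicity $p$.* Let $V'\subset V$ be spanned by the monomials whose total degree in $\xi_1,\dots,\xi_k$ is at most $2(m+1)H_kp/w$.

Give each monomial of $V$ probability proportional to $y^{\text{weight}}$. The exponent of a coordinate of $\xi_j$ then has mean $y^j/(1-y^j)\le p/(jw)$. Markov's inequality gives $|V'|\ge|V|/2$.

Let $\partial_j=\partial/\partial\xi_{j,1}$ for $0\le j\le k$. The matrix $(\partial_i\Phi_j)$ is triangular. Its diagonal entry $(\partial F_a/\partial x_1)(\xi_0)$ is generically nonzero on $I$. So $Q$ vanishes to order at least $p$ along $I$ exactly when $\partial^{\mathbf i}Q|_I=0$ for all $\mathbf i\in\mathbb N^{\ell}$ with $|\mathbf i|<p$.

The operator $\partial^{\mathbf i}$ preserves $V$ and lowers the weight by $\sum j\,i_j$. If no nonzero $Q\in V'$ satisfied all these conditions, we would have
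$$\frac{|V|}2\le|\overline V|\sum_{|\mathbf i|<p}y^{\sum j i_j}
\le|\overline V|\exp(\tau)\prod_{j=0}^k\Big(1-\exp\big(-\tfrac{\tau+jw}p\big)\Big)^{-1}.$$
The second inequality uses $1\le\exp(\tau-\tau|\mathbf i|/p)$ for $|\mathbf i|<p$. The last product is asymptotic to $p^\ell/\prod(\tau+jw)$. For large $p$ this contradicts (1) and (2). So a nonzero $Q$ exists.

*Step 3. Invariance.* Homogenize $Q$ in $x$. Its degree $b$ is at most $\beta p+2(m+1)H_kp/w$.

Consider the polynomials over $\Bbbk$ that are homogeneous of degree $b$ in $x$, have degree at most $\alpha p$ in $a$, and vanish to order at least $p$ along the generic fibre of $\mathcal I$. They form a nonzero finite-dimensional space. Since $F(\lambda x)=\lambda^dF(x)$, this space is stable under the unipotent group of units with $\lambda(0)=1$. It therefore has a nonzero fixed vector.

The fixed subspace is stable under rescaling $t$, so it contains a nonzero weight-homogeneous element. Clear its denominators in $\mathbf F$. The resulting polynomial vanishes to order at least $p$ at the generic point of $\mathcal I$. Since $\mathcal I$ is smooth and irreducible, property 3 follows. ∎

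Call $F\in S_d$ *admissible* for $P$ if $F=F_a$ for some $(\mathbf F,a)$ such that the polynomial $P(\mathbf F,\cdot,\cdot)$ is nonzero.

**Lemma 6.** *The non-admissible forms make up a closed subset of $S_d$ of codimension greater than $c$.*

*Proof.* The set $\Omega=\{\mathbf F:P(\mathbf F,\cdot,\cdot)\ne0\}$ is open and nonempty. The admissible forms are the union of the images of $\Omega$ under the linear surjections $\mathbf F\mapsto F_a$, so they form an open set. Its complement misses the image of a general affine-linear map $\mathbb C^c\to S_d$. A nonempty subvariety of codimension at most $c$ would meet that image. ∎

## 3. An inequality over algebraic curves

Let $Y$ be a smooth projective curve with function field $K$. For a coherent sheaf $\mathcal E$ on $Y$, let $\mu_{\min}(\mathcal E)$ be the least slope of a nonzero locally free quotient, or $+\infty$ if there is none. We use three standard facts; see [Laz, §6.4].

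- **(S1)** If $\mathcal E'\to\mathcal E\to\mathcal E''\to0$ is exact, then $\mu_{\min}(\mathcal E)\ge\min\{\mu_{\min}(\mathcal E'),\mu_{\min}(\mathcal E'')\}$. In particular, a generically surjective map cannot decrease $\mu_{\min}$.
- **(S2)** $\mu_{\min}$ is additive on tensor products of vector bundles.
- **(S3)** If a vector bundle $\mathcal E$ surjects onto a line bundle $\Lambda$, the kernel has $\mu_{\min}\ge2\mu_{\min}(\mathcal E)-\deg\Lambda$. Indeed, the kernel is a quotient of $\bigwedge^2\mathcal E\otimes\Lambda^{-1}$.

Let $E$ be an effective divisor on $Y$ of degree $R$, and put
$$\mathcal A=\bigoplus_{j=0}^k\mathcal O_Y(jE)\,t^j\subset K[t]/(t^{k+1}).$$
If $s_E$ is a local equation of $E$ and $t'=t/s_E$, then locally $\mathcal A=\mathcal O_Y[t']/(t'^{\,k+1})$.

A *jet over $(Y,E)$* is a morphism $\gamma:\operatorname{Spec}\mathcal A\to\mathbb P^m$. Setting $t=0$ gives a map $Y\to\mathbb P^m$. Let $L$ be the pullback of $\mathcal O(1)$ by this map, and put $h=\deg L\ge0$.

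Write $\mathcal L^i=\gamma^*\mathcal O(i)$. This is an invertible $\mathcal A$-module, hence a vector bundle of rank $k+1$ on $Y$. It is filtered by the order of vanishing in $t$. The graded pieces are the line bundles $L^i(jE)$, of degree $ih+jR$.

Fix positive integers $e,q,\rho$ with
$$\rho\le k\le q\rho,\qquad d\ge4qe. \tag3$$
Call $\gamma$ *nondegenerate* if $S_e\otimes K\to(\mathcal L^e\otimes K)/(t^{\rho+1})$ is surjective.

Fix an auxiliary polynomial $P$ of type $(A,b,p)$ and an admissible form $F$. Put
$$\kappa_0=\frac{b+4qe(A+b)}p. \tag4$$
Constants implied by $O(R)$ depend only on these fixed data, and not on $Y$, $E$ or $\gamma$.

**Proposition 7.** *Let $\gamma$ be nondegenerate, and suppose that $dF$ vanishes nowhere on the image of $Y$. Let $\Delta$ be an effective divisor with $\deg\Delta\le dh$ and $F(\gamma)\in H^0(Y,\mathcal L^d(-\Delta))$. Then*
$$\deg\Delta\le\kappa_0h+O(R).$$

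The case $F(\gamma)=0$ is allowed. We first prove two lemmas under the same hypotheses. Put $e'=2qe$, so that $d\ge2e'$.

**Lemma 8.** *For each $0\le j\le k$ there are a vector bundle $\mathcal G_j$ with $\mu_{\min}(\mathcal G_j)\ge-e'h-O(R)$ and a map $\mathcal G_j\to S_{e'}\otimes\mathcal O_Y$ whose image in $\mathcal L^{e'}$ has order exactly $j$ in $t$.*

*Proof.* Put $h'=eh+kR$ and $N_0=\dim S_e$. For $0\le j\le\rho+1$, let $\mathcal N_j\subset S_e\otimes\mathcal O_Y$ consist of the forms of order at least $j$ on $\gamma$. By nondegeneracy it has rank $N_0-j$. Let $\mathcal B_j\subset\mathcal N_j$ be the part of the Harder–Narasimhan filtration with slopes at least $-h'$.

Choose $\lambda>h'$ sufficiently close to $h'$. Then $\mathcal B_j$ maximizes $\deg+\lambda\operatorname{rk}$ among the subsheaves of $\mathcal N_j$. Call the maximum $\psi_j$. Subsheaves of a trivial bundle have nonpositive degree, so
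$$\psi_0=\lambda N_0,\qquad\psi_j\le\lambda(N_0-j).$$

Call $j\le\rho$ *good* if $\mathcal B_j\not\subset\mathcal N_{j+1}$. If $j$ is not good, then $\psi_{j+1}\ge\psi_j$. If $j$ is good, then $\mathcal B_j/(\mathcal B_j\cap\mathcal N_{j+1})$ is a line bundle inside $L^e(jE)$, so $\psi_{j+1}\ge\psi_j-\lambda-h'$.

It follows that, for $j\le\rho$, the number of good indices in $[0,j]$ is at least
$$\frac{\lambda(j+1)}{\lambda+h'}>\frac{j+1}2.$$
By the pigeonhole principle, as in Schnirelmann's argument, every $j\le\rho$ is a sum of two good indices. So every $j\le k$ is a sum of $2q$ good indices.

Take for $\mathcal G_j$ the tensor product of the corresponding bundles $\mathcal B_i$, with the multiplication map. Orders add, and (S2) gives the slope bound. ∎

Now linearize the equations $\Phi_j$ in both the form and the jet. Define
$$\mathcal T=(S_d\otimes\mathcal O_Y)\oplus(\mathcal L^1)^{\oplus(m+1)},$$
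$$\Theta:\mathcal T\to\mathcal L^d,\qquad\Theta(G,v)=G(\gamma)+\sum_iv_i\,\frac{\partial F}{\partial x_i}(\gamma).$$
When $F(\gamma)$ is generically invertible, the coefficient of $t^j$ in $\Theta(G,0)/F(\gamma)$ is $\nabla_D^jG/(j!\,F)$. Thus $\Theta$ collects the logarithmic connections of [BD].

Since $dF$ has no zero along $Y$, the map $\Theta$ is already surjective on the second summand.

**Lemma 9.** $\mu_{\min}(\ker\Theta)\ge-2e'h-O(R)$.

*Proof.* Let $\mathcal T_j\subset\mathcal T$ be the subsheaf on which $\Theta$ has order at least $j$. Then $\mu_{\min}(\mathcal T_0)\ge0$ and $\mathcal T_{k+1}=\ker\Theta$. Moreover $\mathcal T_{j+1}$ is the kernel of the leading coefficient map $\phi:\mathcal T_j\to\Lambda:=L^d(jE)$.

Let $\mathcal V\subset(\mathcal L^1)^{\oplus(m+1)}$ consist of the vectors of order at least $j$, so that $\mu_{\min}(\mathcal V)\ge0$. Put $\mathcal W=\mathcal G_j\otimes S_{d-e'}$. There is a natural map $\chi:\mathcal W\oplus\mathcal V\to\mathcal T_j$.

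The composite $\phi\chi$ is surjective at every point, because its restriction to $\mathcal V$ is. Hence, with $\mathcal K=\ker\phi\chi$, the sequence
$$\mathcal K\to\mathcal T_{j+1}\to\mathcal T_j/\operatorname{im}\chi\to0$$
is exact. By (S1),
$$\mu_{\min}(\mathcal T_{j+1})\ge\min\{\mu_{\min}(\mathcal T_j),\mu_{\min}(\mathcal K)\}.$$
It suffices to show that $\mu_{\min}(\mathcal K)\ge-2e'h-O(R)$.

Write the image of $\mathcal G_j$ in $L^{e'}(jE)$ as $\Lambda'=L^{e'}(jE-Z)$, with $Z$ effective. Lemma 8 gives $\deg Z\le2e'h+O(R)$. The image of $\mathcal W$ in $\Lambda$ is $\Lambda(-Z)$. So the projection of $\mathcal K$ to $\mathcal V$ contains $\mathcal V(-Z)$, and its $\mu_{\min}$ is at least $-2e'h-O(R)$.

The kernel of that projection is $\ker(\mathcal W\to\Lambda)$. It is an extension of $\ker(\mathcal G_j\to\Lambda')\otimes L^{d-e'}$ by $\mathcal G_j\otimes\mathcal M$, where $\mathcal M=\ker(S_{d-e'}\otimes\mathcal O_Y\to L^{d-e'})$. By (S3), the first of these bundles has
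$$\mu_{\min}\ge-3e'h+(d-e')h-O(R)\ge-2e'h-O(R).$$
The bundle $\mathcal M$ is a quotient of $S_{d-e'-1}\otimes\ker(S_1\otimes\mathcal O_Y\to L)$. Thus $\mu_{\min}(\mathcal M)\ge-h$ by (S3), and
$$\mu_{\min}(\mathcal G_j\otimes\mathcal M)\ge-(e'+1)h-O(R).$$
Applying (S1) completes the proof. ∎

*Proof of Proposition 7.* Write $F=F_{a^0}$ with $P(\mathbf F,\cdot,\cdot)\ne0$. Define
$$Q(G,a,x)=P\Big(F_0+G-\sum_i a_iF_i,\ F_1,\dots,F_c;\ a^0+a;\ x\Big).$$
The form attached to the parameters on the right is $F+G$.

Locally on $Y$, trivialize $\mathcal L^1$ and represent $\gamma$ by $x\in\mathcal A^{m+1}$, expanded in powers of $t'$. By property 2, the local expressions $Q(G,a,x+v)$ glue to a polynomial map
$$\mathcal T\oplus\mathcal O_Y^c\longrightarrow L^b(WE).$$
Let $Q_\mu$ be its lowest nonzero homogeneous component, of degree $\mu$.

On the linear subspace $G=\sum a_iF_i$, this map is $P(\mathbf F,a^0+a,x+v)$. That is a nonzero polynomial in $(a,v)$ of degree at most $A+b$. Therefore
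$$\mu\le A+b.$$

Put $\mathcal T'=\Theta^{-1}(\mathcal L^d(-\Delta))\oplus\mathcal O_Y^c$, a subsheaf of full rank. The graded pieces of $\mathcal L^d(-\Delta)$ have nonnegative degree. Lemma 9 and (S1) give
$$\mu_{\min}(\mathcal T')\ge-2e'h-O(R).$$

We claim that $Q_\mu$ maps $\mathcal T'$ into $L^b(WE-p\Delta)$. Work over the local ring $\mathcal O$ of a point of $Y$, with local equation $s_\Delta$ for $\Delta$. Let $(G,v,a)$ be a section of $\mathcal T'$.

Some $(\partial F/\partial x_i)(x)$ is a unit of $\mathcal A$. By Hensel's lemma we can correct the $i$-th coordinate to obtain $x_\varepsilon\in\mathcal A[[\varepsilon]]^{m+1}$ with
$$x_\varepsilon\equiv x+\varepsilon v\pmod{\varepsilon^2},\qquad(F+\varepsilon G)(x_\varepsilon)=F(x)+\varepsilon\,\Theta(G,v).$$
The right side of the second equation is divisible by $s_\Delta$.

The arc $(\varepsilon G,\varepsilon a,x_\varepsilon)$ defines a morphism $\operatorname{Spec}\mathcal O[[\varepsilon]]\to\mathcal X$, along which every $\Phi_j$ is divisible by $s_\Delta$. By property 3, the series $Q(\varepsilon G,\varepsilon a,x_\varepsilon)$ is divisible by $s_\Delta^p$. Its coefficient of $\varepsilon^\mu$ is $Q_\mu(G,v,a)$. This proves the claim.

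Polarizing gives a nonzero map $\mathcal T'^{\otimes\mu}\to L^b(WE-p\Delta)$. By (S1) and (S2),
$$bh+WR-p\deg\Delta\ge-(A+b)\big(2e'h+O(R)\big).$$
Since $2e'=4qe$, this is the assertion. ∎

## 4. Passage to entire curves

Keep $P$, $F$, the conditions (3) and the number $\kappa_0$ of (4). Put $D=\{F=0\}\subset\mathbb P^m$.

**Proposition 10.** *Let $\kappa_0<\kappa<d$, and let $f:\mathbb C\to\mathbb P^m$ be an entire curve. Suppose that the forms of degree $e$, restricted to $f$, span a space of dimension at least $\rho+1$. Suppose also that $dF$ has no zero on the Zariski closure of $f(\mathbb C)$. Then $f(\mathbb C)\not\subset D$, and*
$$(d-\kappa)T_f(r)\le N_f^{[k]}(r,D)+o(T_f(r))\quad\|.$$

*Proof. Step 1. A model of the jet closure.* Write $f=[f_0:\dots:f_m]$. Let $B$ be a smooth projective model of the Zariski closure of the $k$-jet lift of $f$, with a morphism $\pi:B\to\mathbb P^m$. Then $f$ lifts to a Zariski-dense holomorphic curve $g:\mathbb C\to B$. Put $H=\pi^*\mathcal O(1)$.

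Over the chart $x_i\ne0$, the derivatives $(f_l/f_i)^{(j)}$ with $1\le j\le k$ are rational functions on $B$. Give them weight $j$. Consider the fractional ideal generated by $1$ and all their monomials of weight at most $k$. By the chain rule it does not depend on the chart. After blowing up, it equals $\mathcal O_B(E)$ for an effective divisor $E$.

The Taylor polynomials $\sum_j(f_l/f_i)^{(j)}t^j/j!$ now define a morphism
$$\Gamma:\operatorname{Spec}\bigoplus_{j=0}^k\mathcal O_B(jE)t^j\to\mathbb P^m.$$

If $F(f)\equiv0$, then $F(\Gamma)=0$, and we let $\Delta$ be any member of $|dH|$. Otherwise, we blow up further so that the zero scheme of the vector bundle section $F(\Gamma)$ is a Cartier divisor $\Delta$. In that case $\Delta\le\pi^*D$.

*Step 2. Pseudoeffectivity.* Linearly independent meromorphic functions have nonzero Wronskian. So $\Gamma$ is nondegenerate on a dense open subset of $B$. Proposition 7 therefore applies to the normalization of every curve $Y$ that meets a suitable dense open set. It gives an integer $C_1\ge0$, independent of $Y$, such that
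$$(\kappa_0H+C_1E-\Delta)\cdot Y\ge0.$$

By [BDPP, Theorem 0.2], a $\mathbb Q$-divisor on a projective manifold is pseudoeffective if it has nonnegative degree on every covering family of curves. Let $H'$ be very ample and let $\varepsilon>0$ be rational. Then $\kappa_0H+C_1E-\Delta+\varepsilon H'$ is $\mathbb Q$-linearly equivalent to an effective divisor. Since $g$ is Zariski dense, the First Main Theorem gives
$$T_g(r,\Delta)\le\kappa_0T_f(r)+C_1T_g(r,E)+\varepsilon T_g(r,H')+O(1).\tag5$$

*Step 3. The error terms.* Put $\omega=\sum\log^+|\phi^{(j)}/\phi|$. The sum is over $1\le j\le k$ and over the nonzero functions $\phi$ of the form $f_l/f_i$ or $F(f)/f_i^d$. By the lemma on the logarithmic derivative, the mean of $\omega$ on the circle of radius $r$ is $o(T_f(r))\ \|$. For rational $\phi$ the corresponding terms are bounded.

At each point of $\mathbb C$ choose $i$ with $|f_i|$ maximal. Then $|(f_l/f_i)^{(j)}|\le\exp\omega$. So a Weil function of $E$ is at most $k\omega+O(1)$ along $g$. Also $g$ avoids $E$, because these derivatives are holomorphic where $f_i\ne0$. Hence $T_g(r,E)=o(T_f(r))\ \|$.

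Every rational function on $B$ is a rational expression in derivatives of the $f_l/f_i$. Hence $T_g(r,H')=O(T_f(r))\ \|$. Taking $\varepsilon$ small in (5), we obtain
$$T_g(r,\Delta)\le\kappa T_f(r)+o(T_f(r))\quad\|.\tag6$$

*Step 4. Conclusion.* If $F(f)\equiv0$, the left side of (6) is $dT_f(r)+O(1)$. This is impossible, since $\kappa<d$.

So $\phi=F(f)/f_i^d$ is nonzero, and the ideal of $\Delta$ is locally generated by the functions $s_E^j\phi^{(j)}$ for $0\le j\le k$. With $i$ chosen as in Step 3, a Weil function of $\Delta$ is at least $-\log|\phi|-\omega-O(1)$ along $g$. At a zero of $F(f)$ of order $l$, the divisor $g^*\Delta$ has multiplicity at least $l-\min(l,k)$. Therefore
$$T_g(r,\Delta)\ge m_f(r,D)+N_f(r,D)-N_f^{[k]}(r,D)-o(T_f(r))\quad\|.$$
Since $m_f+N_f=dT_f+O(1)$, this and (6) prove the proposition. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

The hypothesis $d>\kappa$ forces $d>\nu$, and then $d>108(s+3)\nu$. In particular $d\ge8s$ and $d\ge2n-2$.

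*Parameters.* For each $2\le m\le n$ take
$$k=sm,\qquad c=(m+1)n,\qquad z=\nu/d,\qquad\theta=z^{-m/\ell},$$
$$\tau=\ell,\qquad w=\frac1{4\theta},\qquad\alpha=\frac{16\theta c}\ell,\qquad\beta=\frac{16\theta\nu m}\ell.$$
Then $u=\ell/(8\theta)$. The inequality of arithmetic and geometric means gives $\prod(u+jw)\le(\ell/4\theta)^\ell$, while $\prod(\tau+jw)\ge\ell^\ell$. So the left side of (1) is at most $(\exp(1)/4)^\ell$. This is less than $1/2$, because $\ell\ge3$.

Proposition 5 gives an auxiliary polynomial $P_m$. Using $m+1\le3m/2$, $\nu\ge3n/2$ and $nH_k\le\nu$, we find
$$\alpha\le16\theta\nu/s,\qquad\beta\le16\theta\nu/s,\qquad2(m+1)H_k/w\le12\theta\nu.$$
Also $\theta\le(d/\nu)^{n/(sn+1)}$. With $e=1$ and $q=2s$, formula (4) gives
$$\kappa_0\le9s\,\frac{A+b}p\le(108s+288)\,\theta\nu<\kappa.\tag7$$

*The open set.* A general form $F$ of degree $d$ on $\mathbb P^n$ has the following properties.

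- The hypersurface $D=\{F=0\}$ is smooth and contains no line.
- For every $2\le m\le n$ and every $m$-plane $\Pi$, the form $F|_\Pi$ is admissible for $P_m$ in suitable coordinates on $\Pi$.

The first holds because $d\ge2n-2$. For the second, cover the Grassmannian by its standard affine charts. Over a chart, restriction to $\Pi$ is a linear surjection onto $S_d$ that depends algebraically on $\Pi$. By Lemma 6, the pairs $(F,\Pi)$ with $F|_\Pi$ non-admissible have codimension greater than $c$. Since $c\ge(m+1)(n-m)$, the dimension of the Grassmannian, these pairs do not dominate the space of forms.

*Application to a curve.* Let $f$ be an entire curve. Let $\Pi_0$ be its linear span, of dimension $\rho\ge1$, and put $m=\min(n,2\rho)$. We choose an $m$-plane $\Pi\supset\Pi_0$ such that $d(F|_\Pi)$ has no zero on $\Pi_0$.

If $m=n$, take $\Pi=\mathbb P^n$. Otherwise, note that $D\cap\Pi_0$ has dimension $\rho-1$, because $D$ contains no line. The directional derivatives of $F$ form a base-point-free linear system. So the derivatives along $\rho$ general vectors have no common zero on $D\cap\Pi_0$. Let $\Pi$ be spanned by $\Pi_0$ and these vectors. Outside $D$, the differential $d(F|_\Pi)$ is nonzero by Euler's identity.

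We have $\rho\le k=sm\le2s\rho$, so (3) holds with $e=1$ and $q=2s$. By (7), Proposition 10 applies to $f:\mathbb C\to\Pi$. Since $N_f^{[sm]}\le N_f^{[sn]}$, the theorem follows. ∎

### Proof of Corollary 2

Parts (a) and (c) are trivial when $d\le\kappa$.

(a) Take $s=\lceil\log d\rceil$. Then $(d/\nu)^{n/(sn+1)}\le\exp(1)$, so $\kappa=O(n\log d\,\log(n\log d))$. Theorem 1 gives $\delta_f(D)\le\kappa/d$.

(b) Take $s=10$. Then $\nu<n\log(28n)$ and $\kappa\le1404\,\nu(d/\nu)^{1/10}$. Since $3200^{9/10}>1404$, we have $\kappa<d$. By Theorem 1, neither $D$ nor its complement contains an entire curve. Brody's theorem [Br] shows that $D$ is hyperbolic. Green's theorem [Gre] says that, when both $D$ and its complement contain no entire curve, the complement is hyperbolic and hyperbolically embedded.

(c) Take $s=1$. Since $\nu\le n^2\le2^{n+1}$, we have $\kappa\le864\,d^{\,n/(n+1)}$. ∎

### Proof of Theorem 3

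Take $m=n$, $c=0$ and
$$\tau=\lceil2n\log d\rceil,\qquad k=\tau^2,\qquad z=n/d,\qquad\beta=4n^2/\tau,\qquad w=\tfrac12\log\tau.$$
Then $u=\tau/4$. As $d>\kappa\ge165$, we have $\log\tau\ge2$, so $w\ge1$. Hence
$$\sum_{j=0}^k\frac1{\tau+jw}\ge\frac1w\log\Big(1+\frac{kw}\tau\Big)\ge2.$$
It follows that
$$\prod_{j=0}^k\frac{u+jw}{\tau+jw}\le\exp\Big(-\frac{3\tau}4\sum_{j=0}^k\frac1{\tau+jw}\Big)\le\exp(-3\tau/2).$$
So the left side of (1) is at most $\exp(-\tau/2)(d/n)^n\le n^{-n}<1/2$.

Proposition 5 gives an auxiliary polynomial with $A=0$ and
$$\frac bp\le\frac{4n^2}\tau+\frac{4(n+1)(1+2\log\tau)}{\log\tau}<11(n+1).$$
By Lemma 6, a general $F$ is admissible and defines a smooth hypersurface.

Take $\rho=k$ and $q=1$. Then (3) holds, and $\kappa_0=(4e+1)b/p<\kappa$. If $f$ lies on no hypersurface of degree $e$, the forms of degree $e$ span a space of dimension $\binom{n+e}n\ge k+1$ on $f$. Proposition 10 applies. ∎

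### Proof of Corollary 4

If $d\le\exp(n)$, then $k\le4n^4<\binom{n+11}{11}$. The last inequality is checked directly for $n=2,3$. It then follows by induction, since $(1+1/n)^4\le1+11/(n+1)$ for $n\ge3$.

Theorem 3 with $e=11$ gives $\kappa=495(n+1)$. This proves (a), and it proves (b) for $d\le\exp(n)$. For $n\ge13$ and $d>\exp(n)$, we have $d\ge3200\,n\log(28n)$, and Corollary 2(b) applies. ∎
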